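\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\dist}{\operatorname{dist}}

\title{Waring's problem with generic real coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Waring's problem, Diophantine inequalities, gaps between values of forms, metric number theory}

\begin{document}

\begin{abstract}
We ask how many variables a generic real polynomial of degree $k$ needs for the gaps between its values at positive integers to tend to zero. We show that the answer is exactly $k+1$ for positive definite forms of every even degree $k\geq4$, and for sums of polynomials in one variable of degree $k\geq10$. For diagonal forms we show that it is $k+O(1)$, where the circle method gives $2k+1$.
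\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gaps between the values of a real polynomial}

Let $F$ be a real polynomial of degree $k$ in $s$ variables. We say that $F$ \emph{fills the half-line} if, for some $\eta>0$ and \emph{every} sufficiently large real $\mu$, the inequality
\begin{equation}\label{waring}
|F(x)-\mu|<\mu^{-\eta}
\end{equation}
has a solution $x\in\N^s$, where $\N=\{1,2,\dots\}$.

Suppose that $F(x)$ is comparable to $|x|^k$ for large $x\in\N^s$. Then the values of $F$ form a discrete set, and \eqref{waring} says that the gaps between them tend to zero at a polynomial rate. Only $O(\mu^{s/k})$ of these values lie below $\mu$, so the gaps cannot tend to zero unless
\begin{equation}\label{necessary}
s\geq k+1.
\end{equation}
To find how many variables suffice is the real counterpart of Waring's problem. For $k=2$ it is the gap problem of Davenport and Lewis~\cite{DL}.

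\subsection{Generic polynomials}

\subsubsection{Three families}

We consider the following polynomials.
\begin{itemize}
\item \emph{Forms}: $F(x)=\sum_{|\nu|=k}\beta_\nu x^\nu$, where the coefficients of $x_1^k,\dots,x_s^k$ are positive. This includes all positive definite forms.
\item \emph{Additive polynomials}: $F(x)=\sum_{i=1}^s\sum_{d=1}^k\beta_{id}x_i^d$, where each $\beta_{ik}$ is positive.
\item \emph{Diagonal forms}: $F(x)=\sum_{i=1}^s\beta_ix_i^k$, where each $\beta_i$ is positive.
\end{itemize}

\begin{df}
A statement holds for the \emph{generic} member of one of these families if the coefficient vectors $\beta$ for which it fails form a Lebesgue null set.
\end{df}

\subsubsection{The conjecture}

In the classical Waring problem one expects $k+1$ summands to be enough when there is no congruence obstruction. Generic real coefficients leave no such obstruction, and the same heuristic gives the conjecture
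\begin{equation}\label{conjecture}
\text{the generic $F$ fills the half-line whenever $s\geq k+1$.}
\end{equation}
The difficulty lies in the word ``every'' in \eqref{waring}. Let $\mu$ have size $B^k$ and let $s=k+1$. A variance estimate shows that a given unit interval is missed with probability about $B^{-1}$ at most, but there are $B^k$ intervals to consider.

\subsubsection{Known results for individual polynomials}

For irrational positive definite quadratic forms, the gaps tend to zero when $s\geq9$ by Bentkus--G\"otze~\cite{BG}, and when $s\geq5$ by G\"otze~\cite{Gotze}. In higher degree the main tool is the Davenport--Heilbronn method~\cite{DH}. Freeman~\cite{Freeman} treated irrational additive polynomials with $s$ of order $k\log k$; see also Chow~\cite{Chow}.

\subsubsection{Known results for generic polynomials}

\begin{itemize}
\item Br\"udern and Dietmann~\cite{BD} obtained the asymptotic formula for almost all diagonal inequalities in $s\geq2k+1$ variables. The underlying idea, that Weyl sums have square-root size on average over the coefficients, goes back to Jarn\'ik~\cite{Jarnik28} for $k=2$. It gives bounds uniform in $\mu$, and so proves \eqref{conjecture} for additive polynomials and diagonal forms with $s\geq2k+1$ (see Lemma~\ref{sqrt}). This is the convexity barrier of the circle method.
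\item Sun, Wang and Zhao~\cite{SWZ} recently obtained the asymptotic formula of~\cite{BD} for $s\geq k+1$. That formula counts the solutions of one inequality in a growing box, so it does not give \eqref{waring} for every $\mu$.
\item Correlations between the values of generic forms were studied by VanderKam~\cite{VdK} and Blomer--Li~\cite{BL}. These describe typical gaps rather than the largest one.
\end{itemize}
For $k\geq3$, we know of no earlier proof of \eqref{conjecture} with $s\leq2k$ for any of these families.

\subsection{The sharp number of variables through moments}

Our first two theorems prove \eqref{conjecture} in its full range of $s$.

\begin{thm}\label{thmforms}
Let $k\geq3$ and $s\geq k+1$. Then the generic form fills the half-line. In particular, for even $k\geq4$, the gaps between the values of a generic positive definite form tend to zero if and only if $s\geq k+1$.
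\end{thm}

\begin{thm}\label{thmadditive}
Let $k\geq10$. The generic additive polynomial fills the half-line if and only if $s\geq k+1$.
\end{thm}

The key idea comes from the work of Germain and Rydin Myerson~\cite[Sections 5 and 6]{GM} on spectral projectors. To bound from above the number of lattice points in every thin shell of a generic ellipsoid, they take a high moment in both the radius and the coefficients. The moment becomes a count of matrices whose entries are monomials, each matrix weighted by its singular values. The count is made by adding one vector at a time, and the Borel--Cantelli lemma finishes the proof.

To reach lower bounds at the threshold \eqref{necessary} we make two changes.
\begin{itemize}
\item We remove the low frequencies from the counting function first. Well-conditioned matrices then contribute nothing to the moment.
\item We replace a power of one counting function by a product of counting functions over boxes in general position. If $\mu$ is missed, it is missed by every box. Hermite interpolation then shows that the boxes behave almost independently, so $k+1$ of them all fail with probability about $B^{-k-1}$.
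\end{itemize}

\subsection{An amplification argument for diagonal forms}

A diagonal form has too few coefficients for this interpolation. Let $\Gamma(k)$ be the least $s$ for which the generic diagonal form fills the half-line. We determine it up to an absolute constant.

\begin{thm}\label{thmdiagonal}
We have
\begin{align}
\Gamma(k)&\leq k+2+\lfloor\log_2k\rfloor&&(k\geq3),\label{logbound}\\
\Gamma(k)&\leq k+6&&(k\geq10^{16}).\label{sixbound}
\end{align}
In particular $k+1\leq\Gamma(k)\leq k+55$ for every $k\geq3$.
\end{thm}

Some comments on the proof and on what is left open are in order.
\begin{itemize}
\item Each extra generic variable squares the density of the set of exceptional $\mu$, which gives \eqref{logbound}. This step is in the spirit of the relations between exceptional sets of Kawada--Wooley~\cite{KW}, and of Bourgain's doubling argument for Besicovitch sets of planes~\cite{Bourgain}.
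\item For \eqref{sixbound} we count matrices of $k$th powers, following the scheme of~\cite{GM}, to show that the exceptional set is sparse in short intervals. A single extra variable then lowers its density from $B^{-1}$ to $B^{-3k/40}$.
\item We do not prove that $\Gamma(k)=k+1$. Nor do we prove \eqref{conjecture} for additive polynomials with $k\leq9$, and quadratic forms are not treated.
\end{itemize}

\section{Notation}

We write $e(z)=e^{2\pi iz}$ and $\widehat f(\gamma)=\int_\R f(t)e(-\gamma t)\,dt$, and $\mes$ denotes Lebesgue measure. The parameter $B$ is large, $\epsilon>0$ is fixed and sufficiently small in terms of $k$ and $s$, and
\[
W=B^k,\qquad \delta=B^{-\epsilon}W^{-1}.
\]
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $k$, $s$, $\epsilon$ and on all choices made independently of $B$. We write $Y\lessapprox Z$ if $Y\lesssim B^{C\epsilon}Z$, where $C$ depends only on $k$ and $s$. A quantity is \emph{negligible} if it is $O(B^{-A})$ for every $A$.

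The coefficients $\beta$ range over a fixed compact cube $U$, and $\E$ is the average over $U$. An event holds \emph{with high probability} if it holds outside a set of measure $O(B^{-\epsilon})$. By Markov's inequality, $Y\lessapprox\E Y$ with high probability for any $Y\geq0$.

For a polynomial in $n$ variables we write $F(x)/W=\beta\cdot X(x)$. Thus $X(x)$ is the vector of the monomials in the family, divided by $W$. We count $x$ with weights $0\leq\omega\leq1$ supported in
\[
\mathcal B=\Z^n\cap[cB,c^{-1}B]^n,
\]
where $c>0$ is a small constant. On this box $|X(x)|\lesssim1$. Fix a smooth $\chi\geq0$ of integral $1$, supported in $[-\frac12,\frac12]$, and put $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$. The \emph{counting function} of $\omega$ is
\[
r(t)=B^{-n}\sum_x\omega(x)\chi_\delta\big(t-\beta\cdot X(x)\big).
\]
If $r(t)>0$, then $|F(x)-Wt|\leq B^{-\epsilon}$ for some $x\in\N^n$.

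Finally, fix a real even Schwartz function $\psi$ with $\widehat\psi=1$ on $[-1,1]$ and $\widehat\psi=0$ outside $[-2,2]$. We denote by $P_R$ the Fourier multiplier $\widehat\psi(\gamma/R)$.

\section{Bounds on the counting function}

We have
\begin{equation}\label{rhat}
\widehat r(\gamma)=\widehat\chi(\delta\gamma)B^{-n}\sum_x\omega(x)e\big(-\gamma\beta\cdot X(x)\big).
\end{equation}
In particular $r-P_{WB^{2\epsilon}}r$ is negligible, uniformly in $t$ and $\beta$.

\subsection{Low frequencies}

\begin{lem}[The main term]\label{main}
Let $R=B^\kappa$ with $0<\kappa<1$. Single out a coordinate $x_j$, and let $x'$ denote the others. Let $\omega(x)=\omega_0(x_j/B)\mathbf 1_{\mathcal X}(x')$, where $\omega_0$ is a fixed smooth function supported in a compact interval $I_0$. Suppose that, for every $x'\in\mathcal X$, the function $\phi(\xi)=W^{-1}F(x)|_{x_j=B\xi}$ has $\phi'\sim1$ on $I_0$ and takes the value $t$ at a point where $\omega_0=1$. Then
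\[
P_Rr(t)\gtrsim B^{1-n}\#\mathcal X.
\]
\end{lem}

\begin{proof}
The function $\Psi=P_R\chi_\delta$ has integral $1$, and it satisfies $\|\Psi\|_1\lesssim1$, $\|\Psi'\|_1\lesssim R$ and $\int|z\Psi(z)|\,dz\lesssim R^{-1}$. Fix $x'$. Comparing a sum with an integral,
\[
\frac1B\sum_{x_j}\omega_0(x_j/B)\Psi\big(t-\phi(x_j/B)\big)=\int\omega_0(\xi)\Psi(t-\phi(\xi))\,d\xi+O(R/B).
\]
The integral is $\Psi*D(t)$, where $D=(\omega_0/\phi')\circ\phi^{-1}$ is extended by zero. Since $D$ has Lipschitz constant $O(1)$, this equals $D(t)+O(1/R)$, and $D(t)\gtrsim1$. Now sum over $x'$.
\end{proof}

\subsection{Intermediate frequencies}

\begin{lem}[Square-root cancellation]\label{sqrt}
Suppose that $F$ is additive or diagonal, and that $\omega(x)=\prod_i\omega_i(x_i)$ with $0\leq\omega_i\leq1$. Then
\[
\E|\widehat r(\gamma)|\lesssim(B^{-1}+|\gamma|^{-1})^{n/2}.
\]
\end{lem}

\begin{proof}
The normalized sum in \eqref{rhat} is a product of $n$ independent factors. Integrate the squared modulus of one factor against a smooth cutoff $\varrho$ in its leading coefficient. The result is at most
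\[
B^{-2}\sum_{x,y\sim B}\big|\widehat\varrho\big(\gamma(x^k-y^k)/W\big)\big|\lesssim B^{-1}+|\gamma|^{-1},
\]
because $|x^k-y^k|/W\sim|x-y|/B$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Integrating this over $B^{1/2}\leq|\gamma|\lessapprox W$ gives a power saving when $n\geq2k+1$. This is the known range of \eqref{conjecture}.

\subsection{High frequencies: from moments to matrices}

The next lemma is our version of the reduction in~\cite[Section 6.1]{GM}.

\begin{lem}\label{moment}
Let $r_1,\dots,r_m$ be the counting functions of $\omega_1,\dots,\omega_m$. Let $K=O(1)$ be independent of $\beta$ and vanish outside $\mathcal K\subset\R^m$, and put
\begin{equation}\label{shape}
G(t)=\int_{\R^m}K(\gamma)\prod_{l=1}^m\widehat r_l(\gamma_l)e(\gamma_lt)\,d\gamma.
\end{equation}
Then, up to a negligible error,
\[
\E\|G\|_2^2\lesssim B^{-2mn}\sum_{x,y}\mes\mathcal A(x,y).
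\]
The sum is over all $x^{(l)},y^{(l)}\in\operatorname{supp}\omega_l$, for $1\leq l\leq m$. The set $\mathcal A(x,y)$ consists of the $(\gamma,\gamma')\in\R^{2m}$ with $\gamma\in\mathcal K$, $\dist(\gamma',\mathcal K)\leq1$, $|\gamma|+|\gamma'|\lessapprox W$ and
\begin{equation}\label{kernel}
\Big|\sum_{l=1}^m\big(\gamma_lX(y^{(l)})-\gamma_l'X(x^{(l)})\big)\Big|\lessapprox1.
\end{equation}
\end{lem}

\begin{proof}
By Plancherel's theorem, $\|G\|_2^2$ is the integral of
\[
K(\gamma)\overline{K(\gamma')}\prod_l\widehat r_l(\gamma_l)\overline{\widehat r_l(\gamma_l')}
\]
over the hyperplane $\sum\gamma_l=\sum\gamma_l'$, parametrized by all the variables except $\gamma_m'$. Insert \eqref{rhat}, and integrate against a smooth compactly supported $\varrho(\beta)\geq\mathbf 1_U$. This produces $\widehat\varrho$ evaluated at the vector in \eqref{kernel}. Now take absolute values. By the decay of $\widehat\chi$ and $\widehat\varrho$, we may assume that $|\gamma|+|\gamma'|\leq WB^{2\epsilon}$ and that the vector has length at most $B^\epsilon$. Adding any element of $[0,1]$ to $\gamma_m'$ changes that vector by $O(1)$. So the $(2m-1)$-dimensional measure of the remaining region is at most $\mes\mathcal A(x,y)$.
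\end{proof}

We pass from this average to a bound for every $t$ by Bernstein's inequality:
\begin{equation}\label{bernstein}
\|G\|_\infty^2\leq2T\|G\|_2^2\qquad\text{if }\operatorname{supp}\widehat G\subset[-T,T].
\end{equation}

\section{Distances and volumes}

\begin{lem}\label{volume}
Let $Y_1,\dots,Y_b$ be vectors in a Euclidean space, and let $d_l$ be the distance from $Y_l$ to the span of $Y_1,\dots,Y_{l-1}$. The set
\[
\Big\{\gamma\in[-T,T]^b:\Big|\sum_l\gamma_lY_l\Big|\leq\Lambda\Big\}
\]
has measure at most $\prod_l2\min(T,\Lambda/d_l)$, and $|\gamma_b|d_b\leq\Lambda$ on it.
\end{lem}

\begin{proof}
Fix $\gamma_{l+1},\dots,\gamma_b$ and project onto the orthogonal complement of $Y_1,\dots,Y_{l-1}$. This confines $\gamma_l$ to an interval of length $2\Lambda/d_l$, which is centred at $0$ when $l=b$. Apply Fubini's theorem.
\end{proof}

We write $\theta(x,y)=\big|x/|x|-y/|y|\big|$. For $x,y\in\mathcal B$ and any $j$ we have $\theta(x,y)\sim\max_i|x_i/x_j-y_i/y_j|$. Hence
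\begin{equation}\label{separation}
\theta(x,y)\gtrsim B^{-2}\quad\text{unless $x$ and $y$ are proportional.}
\end{equation}

\begin{lem}[Nearly parallel pairs]\label{pairs}
If $n\geq4$ and $B^{-1}\leq\theta_0\leq1$, then
\[
B^{-2n}\sum_{\substack{x,y\in\mathcal B\\ \theta(x,y)\leq\theta_0}}\min\big(W,\theta(x,y)^{-1}\big)\lesssim B^{k-n}+B^{3-n}+\theta_0^{n-2}.
\]
\end{lem}

\begin{proof}
The number of proportional pairs is $\lesssim\sum_{0<|z|\lesssim B}(B/|z|)^2\lesssim B^n$, which gives the first term. If $\theta_1\geq B^{-1}$, then fixing $x$ and $y_1$ shows that $O(B^{2n}\theta_1^{n-1})$ pairs have $\theta\leq\theta_1$. By \eqref{separation}, the pairs with $0<\theta\leq B^{-1}$ give the second term. A dyadic sum over the remaining pairs gives the third.
\end{proof}

\section{Proof of Theorem~\ref{thmforms}}

Fix a form $F^0$ in the family. Let $e_1,\dots,e_s$ be the standard basis, and choose $c_l>0$ with $F^0(c_le_l)=1$. For each $l$, take a weight $\omega_l$ as in Lemma~\ref{main}, with $j=l$. It confines $x_l/B$ to a small neighbourhood of $c_l$, and the other $x_i/B$ to $[c',2c']$, where $c'$ is much smaller. Let $r_l$ be its counting function. If $U$ is a small enough cube around $F^0$ and $J$ a small enough interval around $1$, then Lemma~\ref{main} gives
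\[
P_Rr_l\gtrsim1\quad\text{on }J,\qquad\text{where }R=B^{3/4}.
\]
Put $g_l=(P_{WB^{2\epsilon}}-P_R)r_l$ and $G=g_1\cdots g_s$. Lemma~\ref{moment} applies with $m=n=s$, and $|\gamma_l|\geq R$ on $\mathcal K$.

Let $\Phi(x)=(x^\nu)_{|\nu|=k}$. For $x,y\in\operatorname{supp}\omega_l$, write $\bar x=x/x_l$ and $\bar y=y/y_l$. Then
\[
\gamma_lX(y)-\gamma_l'X(x)=u_l\Phi(\bar x)+\sum_{i\neq l}v_{li}\int_0^1\partial_i\Phi\big(\bar x+z(\bar y-\bar x)\big)\,dz,
\]
where
\[
u_l=\gamma_l(y_l/B)^k-\gamma_l'(x_l/B)^k,\qquad v_{li}=\gamma_l(y_l/B)^k(\bar y_i-\bar x_i).
\]
The vectors $\Phi(e_l)$ and $\partial_i\Phi(e_l)$ are the coordinate vectors belonging to the monomials $x_l^k$ and $x_l^{k-1}x_i$. These $s^2$ monomials are distinct, because $k\geq3$. So if the supports of the weights are small enough, \eqref{kernel} forces $|u_l|+|v_{li}|\lessapprox1$ for all $l$ and $i$.

Writing $\theta_l=\theta(x^{(l)},y^{(l)})$, we obtain $|\gamma_l|\theta_l\lessapprox1$. Hence $\mathcal A(x,y)$ is empty unless every $\theta_l\lessapprox R^{-1}$, and
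\[
\mes\mathcal A(x,y)\lessapprox\prod_{l=1}^s\min(W,\theta_l^{-1}).
\]
The sum over $x$ and $y$ now factors. Since $s\geq k+1\geq4$, Lemma~\ref{pairs} gives $\E\|G\|_2^2\lessapprox B^{-s}$. By \eqref{bernstein},
\[
\E\|G\|_\infty^2\lessapprox B^{k-s}\leq B^{-1}.
\]
Thus $\|G\|_\infty\leq B^{-1/4}$ with high probability. In that case every $t\in J$ has an index $l$ with $|g_l(t)|\leq B^{-1/(4s)}$, and then $r_l(t)\gtrsim1$. Lemma~\ref{BC} proves the first assertion, and \eqref{necessary} gives the second. \qed

\section{Proof of Theorem~\ref{thmadditive}}

Necessity is \eqref{necessary}. For sufficiency we may take $s=k+1$, by giving any further variables a fixed value. Here $X(x)=(x_i^d/W)_{i\leq s,\,d\leq k}$. Fix a coefficient vector $\beta^0$ in the family, and put
\[
\Sigma=\Big\{\xi\in(0,\infty)^s:\sum_i\beta^0_{ik}\xi_i^k=1\Big\}.
\]

\subsection{Points in general position}

Let $\xi_l=(\xi_{li})_i$ and $\zeta_l=(\zeta_{li})_i$ be points of $\R^s$, for $1\leq l\leq s$. Let $\mathcal J\subset\{1,\dots,s\}$ have $\rho\leq k-1$ elements. For $u\in\R^s$ and $v=(v_{li})_{l\in\mathcal J,\,i\leq s}$, put
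\begin{equation}\label{Lid}
L_{id}(u,v)=\sum_{l=1}^su_l\xi_{li}^d+\sum_{l\in\mathcal J}v_{li}\frac{\zeta_{li}^d-\xi_{li}^d}{\zeta_{li}-\xi_{li}},
\end{equation}
where the quotient is read as a polynomial.

\begin{lem}[Interpolation]\label{hermite}
Almost every $(\xi_1^0,\dots,\xi_s^0)\in\Sigma^s$ has the following property. For each $i$ the numbers $\xi^0_{1i},\dots,\xi^0_{si}$ are distinct, and if all $\xi_l,\zeta_l$ are close enough to $\xi_l^0$, then for every such $\mathcal J$,
\[
\max_{i\leq s}\ \max_{k-\rho\leq d\leq k}|L_{id}(u,v)|\gtrsim|u|+|v|.
\]
\end{lem}

\begin{proof}
The first assertion is clear. For the second, by continuity it is enough to show that these $L_{id}$ have no common nonzero root $(u,v)$ when $\xi_l=\zeta_l=\xi^0_l$. The polynomial
\[
Q_i(z)=\int_0^zy^{k-\rho-1}\prod_{l\in\mathcal J}(y-\xi^0_{li})\,dy
\]
is a combination of $z^{k-\rho},\dots,z^k$, and $Q_i'(\xi^0_{li})=0$ for $l\in\mathcal J$. A common root therefore satisfies $\sum_lu_lQ_i(\xi^0_{li})=0$ for each $i$.

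The determinant of $(Q_i(\xi^0_{li}))_{i,l}$ is a polynomial in the points $\xi^0_l$. Evaluate it at $\xi_l^0=c_le_l$, where $c_l=(\beta^0_{lk})^{-1/k}$; these points lie in the closure of $\Sigma$. The matrix is then diagonal. Its $i$th entry is $\int_0^{c_i}y^{k-2}(y-c_i)\,dy$ if $i\in\mathcal J$, and $\int_0^{c_i}y^{k-1}\,dy$ otherwise. Neither is zero. So the determinant does not vanish identically on the connected analytic manifold $\Sigma^s$, and hence it is nonzero almost everywhere.

For such points $u=0$. Then $\sum_{l\in\mathcal J}v_{li}(\xi^0_{li})^{d-1}=0$ for $\rho+1$ consecutive values of $d$, and Vandermonde's determinant gives $v=0$.
\end{proof}

\subsection{Splitting the frequencies}

Choose $k/2=w_1<\dots<w_Q=k$ with steps at most $\epsilon$, and put $w_0=\frac12$ and $w_{Q+1}=k+2\epsilon$. Choose $sQ$ points of $\Sigma$ so that any $s$ of them, in any order, satisfy Lemma~\ref{hermite}.

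Around each point take a product weight $\omega_l$ as in Lemma~\ref{main}. It confines $x_1/B$ to a small interval and the other $x_i/B$ to much smaller ones. Let $r_l$ be its counting function. For a small enough cube $U$ around $\beta^0$ and a small enough interval $J$ around $1$, we have $P_{B^{1/2}}r_l\gtrsim1$ on $J$. Up to a negligible error,
\begin{equation}\label{bands}
r_l=P_{B^{1/2}}r_l+\sum_{j=0}^Qg_{l,j},\qquad g_{l,j}=(P_{B^{w_{j+1}}}-P_{B^{w_j}})r_l.
\end{equation}
By Lemma~\ref{sqrt},
\begin{equation}\label{firstband}
\E\|g_{l,0}\|_\infty\lesssim\int_{B^{1/2}}^{2B^{k/2}}(B^{-1}+\gamma^{-1})^{s/2}\,d\gamma\lesssim B^{-1/2}.
\end{equation}

\subsection{Counting the singular matrices}

\begin{prop}\label{bandmoment}
For each $1\leq j\leq Q$ there is $1\leq m\leq s$ such that the product $G$ of the $g_{l,j}$ over any $m$ distinct indices $l$ satisfies $\E\|G\|_\infty^2\lessapprox B^{-1/2}$.
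\end{prop}

\begin{proof}
Write $w=w_j=k-a$, so that $0\leq a\leq k/2$. We take
\[
m=\lfloor w-\tfrac32\rfloor\quad\text{if }a\geq\tfrac12,\qquad m=s\quad\text{if }a<\tfrac12,
\]
and label the indices $1,\dots,m$. Lemma~\ref{moment} and \eqref{bernstein} give, up to a negligible error,
\begin{equation}\label{target}
\E\|G\|_\infty^2\lessapprox B^{w-2ms}\sum_{x,y}\mes\mathcal A(x,y).
\end{equation}
On $\mathcal A(x,y)$ we have $|\gamma_l|\geq B^w$ for each $l$, and $|\gamma|+|\gamma'|\lessapprox B^w$.

\medskip
\noindent\underline{Step 1: distances between rows.}
Put $Y_l=X(x^{(l)})$, $D_l=X(y^{(l)})-X(x^{(l)})$ and $u=\gamma-\gamma'$. The vector in \eqref{kernel} is $\sum u_lY_l+\sum\gamma_lD_l$. For any real coefficients, the $(i,d)$ component of $\sum_lu_lY_l+\sum_{l\in\mathcal J}\gamma_lD_l$ is $B^{d-k}L_{id}(u,v)$, where
\[
\xi_l=x^{(l)}/B,\qquad\zeta_l=y^{(l)}/B,\qquad v_{li}=\gamma_l(\zeta_{li}-\xi_{li}).
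\]
Apply Lemma~\ref{hermite}, adding further points with $u_l=0$ if $m<s$. If $\#\mathcal J=\rho\leq k-1$ and $x^{(l)}\neq y^{(l)}$ for all $l\in\mathcal J$, we get
\[
\Big|\sum_lu_lY_l+\sum_{l\in\mathcal J}\gamma_lD_l\Big|\gtrsim B^{-\rho}\Big(|u|+B^{-1}\sum_{l\in\mathcal J}|\gamma_l|\Big).
\]
List first the $Y_l$ and then the nonzero $D_l$. Each $Y_l$ is then at distance $\gtrsim1$ from the span of its predecessors. For $\rho\leq k-1$, the $\rho$th nonzero $D_l$ is at distance $\gtrsim B^{-\rho-1}$ from the span of its predecessors.

Suppose that exactly $\rho$ of the $D_l$ are nonzero, with $1\leq\rho\leq w-\frac32$. If $\mathcal A(x,y)$ were nonempty, the last assertion of Lemma~\ref{volume} would give $B^{w-\rho-1}\lessapprox1$, which is false. So only $\rho=0$ and $\rho>w-\frac32$ contribute to \eqref{target}.

\medskip
\noindent\underline{Step 2: the diagonal.}
There are $O(B^{ms})$ pairs $(x,y)$ with $\rho=0$, and for each of them $\mes\mathcal A(x,y)\lessapprox B^{wm}$. They contribute $\lessapprox B^{w-m(1+a)}$ to \eqref{target}. If $m=s$, the exponent is at most $-1$. If $a\geq\frac12$, then
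\[
m(1+a)-w>a(k-a-\tfrac52)-\tfrac52\geq1,
\]
by concavity on $\frac12\leq a\leq k/2$ and the assumption $k\geq10$. In this second case no other pairs contribute, because $\rho\leq m\leq w-\frac32$.

From now on $a<\frac12$ and $m=s$. The remaining pairs have $\rho\geq k-1$. Use Lemma~\ref{volume} with the distance bounds for the $Y_l$ and the first $k-2$ nonzero $D_l$, and with the bound $|\gamma_l|\lessapprox B^w$ for the other three $D_l$. This gives
\begin{equation}\label{smallvolume}
\mes\mathcal A(x,y)\lessapprox B^{3w}\prod_{i=1}^{k-2}B^{i+1}=B^{3w+(k-2)s/2}.
\end{equation}

\medskip
\noindent\underline{Step 3: the number of remaining pairs.}
Fix $x$. We claim that $\mathcal A(x,y)$ is nonempty for only $\lessapprox B^{s(3+a)}$ choices of $y$.

Cover the possible $(\gamma,\gamma')$ by $\lessapprox B^{2s}$ cubes of side $B^{w-1}$. In each cube fix a point $B^w(b,b')$ with all $|b_l|\geq1$. If $\mathcal A(x,y)$ meets this cube, then for every $i$,
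\begin{equation}\label{column}
\Big|\sum_{l=1}^s\big(b_l\zeta_{li}^d-b_l'\xi_{li}^d\big)\Big|\lessapprox B^{-1}+B^{a-d}\qquad(1\leq d\leq k).
\end{equation}
For $d\geq2$ the right-hand side is $O(B^{-1})$. Fix $i$. Specify $y_i^{(s)}$, and specify the sum with $d=1$ to within $B^{-1}$. This can be done in $\lessapprox B^{1+a}$ ways. Two solutions $\zeta,\tilde\zeta$ of \eqref{column} with the same data satisfy
\[
\Big|\sum_{l=1}^kb_l(\zeta_{li}-\tilde\zeta_{li})\frac{\zeta_{li}^d-\tilde\zeta_{li}^d}{\zeta_{li}-\tilde\zeta_{li}}\Big|\lessapprox B^{-1}\qquad(1\leq d\leq k).
\]
The matrix of quotients is close to the invertible matrix $\big(d(\xi^0_{li})^{d-1}\big)_{l,d\leq k}$, provided the supports of the weights are small enough. Hence $|\zeta_{li}-\tilde\zeta_{li}|\lessapprox B^{-1}$. So each column $(y_i^{(l)})_l$ has $\lessapprox B^{1+a}$ possible values. Multiplying over the $s$ columns and summing over the cubes proves the claim.

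\medskip
\noindent\underline{Step 4: conclusion.}
There are $O(B^{s^2})$ choices of $x$. By \eqref{smallvolume} and Step 3, the remaining pairs contribute to \eqref{target} a power of $B$ with exponent
\[
4w-s^2+s(3+a)+\frac{(k-2)s}2=\frac{-k^2+9k+2}2+(k-3)a\leq\frac{-k^2+10k-1}2.
\]
This is at most $-\frac12$ when $k\geq10$.
\end{proof}

\subsection{The end of the argument}

By \eqref{firstband} and Proposition~\ref{bandmoment}, with high probability all the $g_{l,0}$ and all the products $G$ are bounded by $B^{-1/10}$. Assume this, and let $t\in J$. For each $1\leq j\leq Q$, at most $s-1$ indices $l$ have $|g_{l,j}(t)|>B^{-1/(10s)}$. There are $sQ$ indices, so one of them satisfies the opposite inequality for every $j$. For this index \eqref{bands} gives $r_l(t)\gtrsim1$. Lemma~\ref{BC} completes the proof. \qed

\section{Proof of Theorem~\ref{thmdiagonal}}

We may assume that $\beta\in[1,2]^s$. Indeed, any positive diagonal form can be brought into this range by substituting $q_ix_i$ for $x_i$ and dividing by an integer, and there are only countably many such operations. Let $s$ be the right-hand side of \eqref{logbound} or of \eqref{sixbound}.

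\subsection{Squaring the exceptional set}

For $n\leq s$ let $F_n=\sum_{i\leq n}\beta_ix_i^k$, and put
\[
\mathcal E_n=\big\{t\in[2^{n-s-1},1]:|t-F_n(x)/W|>2\delta\text{ for all }x\in\N^n\big\}.
\]
If $\mes\mathcal E_s<\delta$, then every $t\in[\frac12,1]$ is within $3\delta$ of a value of $F_s/W$. By Lemma~\ref{BC}, it is enough to prove that $\mes\mathcal E_s<\delta$ with high probability. Directly from the definition,
\begin{equation}\label{descent}
t\in\mathcal E_{n+1},\quad x\in\N,\quad x^k\leq2^{-s-2}W\quad\Longrightarrow\quad t-\beta_{n+1}x^k/W\in\mathcal E_n.
\end{equation}

\begin{lem}\label{squaring}
With high probability, $\mes\mathcal E_{n+1}\lessapprox(\mes\mathcal E_n)^2$.
\end{lem}

\begin{proof}
Fix $\beta_1,\dots,\beta_n$. Choose two values $T_1,T_2$ of $x^k/W$ allowed in \eqref{descent}, with $|T_1-T_2|\sim1$. The linear map
\[
(t,\beta_{n+1})\mapsto(t-\beta_{n+1}T_1,\ t-\beta_{n+1}T_2)
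\]
has determinant of size $\sim1$, and it sends the pairs with $t\in\mathcal E_{n+1}$ into $\mathcal E_n\times\mathcal E_n$. Hence $\int_1^2\mes\mathcal E_{n+1}\,d\beta_{n+1}\lesssim(\mes\mathcal E_n)^2$. Apply Markov's inequality.
\end{proof}

For $n=k+1$ or $k+2$, let $r$ be the counting function of $F_n$ with the following weight, where $c'$ is a small constant. The variable $x_1$ is a prime in $[2c'B,3c'B]$, and $x_2,\dots,x_{n-1}$ lie in $[c'B,2c'B)$. The last variable has a smooth weight $\omega_0(x_n/B)$, with $\omega_0=1$ on $[c',2]$. These vectors are primitive, so no two of them are proportional. Lemma~\ref{main} gives
\begin{equation}\label{maindiagonal}
P_Rr\gtrsim1/\log B\quad\text{on }[2^{-s-2},2].
\end{equation}
Now $X(x)=((x_i/B)^k)_{i\leq n}$, and on $\mathcal B$ we have
\begin{equation}\label{angles}
\dist\big(X(y),\R X(x)\big)\sim\theta(x,y).
\end{equation}

\begin{proof}[Proof of \eqref{logbound}]
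Take $n=k+2\geq5$ and $R=B^{3/4}$. Lemmas~\ref{moment}, \ref{volume} and~\ref{pairs}, with \eqref{angles}, give $\E\|(1-P_R)r\|_2^2\lessapprox B^{-2}$. Since $r=0$ on $\mathcal E_n$, it follows from \eqref{maindiagonal} that $\mes\mathcal E_{k+2}\lessapprox B^{-2}$ with high probability. Apply Lemma~\ref{squaring} $j=\lfloor\log_2k\rfloor$ times. As $2^{j+1}\geq k+1$, we obtain $\mes\mathcal E_s\lessapprox B^{-k-1}$, so $\mes\mathcal E_s<\delta$.
\end{proof}

For the rest of this section $k\geq10^{16}$ and $n=k+1$. We shall prove that, with high probability,
\begin{equation}\label{goal}
\mes\mathcal E_{k+2}\lessapprox W^{-3/40}.
\end{equation}
Four applications of Lemma~\ref{squaring} then give $\mes\mathcal E_{k+6}\lessapprox W^{-6/5}$, and \eqref{sixbound} follows.

\subsection{Counting matrices of $k$th powers}

Let $\mathbf P$ and $\mathbf E$ refer to independent uniform choices of integers in $[cB,c^{-1}B]$. The first lemma uses Jarn\'ik's argument for convex curves~\cite{Jarnik26}.

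\begin{lem}\label{curve}
Let $p\geq2$, and let $c_1,\dots,c_p=O(1)$ satisfy $|c_1|\gtrsim1$ and $|c_2|\gtrsim B^{-2}$. Then
\[
\mathbf P\Big(\Big|(y/B)^k-\sum_{l=1}^pc_l(x_l/B)^k\Big|\leq B^{-6}\Big)\lesssim B^{-4/3}.
\]
\end{lem}

\begin{proof}
The $x_l$ leave at most one value for $y$. Put $\tau=\sum_{l\geq2}c_l(x_l/B)^k$. Given $x_3,\dots,x_p$, only $O(1)$ values of $x_2$ have $|\tau|<B^{-3}$. So this case contributes $O(B^{-2})$.

Otherwise fix $x_2,\dots,x_p$, and let $f(x)=(c_1x^k+\tau B^k)^{1/k}$. A solution has $y=f(x_1)+O(B^{-5})$. By monotonicity, all the relevant $x_1$ lie in one interval on which $x\sim B$ and $f\sim B$. There
\[
f''(x)=(k-1)c_1\tau B^kx^{k-2}f(x)^{1-2k},\qquad\text{so}\qquad B^{-4}\lesssim|f''|\lesssim B^{-1}.
\]
Take three solutions $(z_i,y_i)$ with $z_1<z_2<z_3$. The determinant with rows $(1,z_i,y_i)$ is an integer, and for some $z\in[z_1,z_3]$ it equals
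\[
\tfrac12f''(z)(z_2-z_1)(z_3-z_1)(z_3-z_2)+O\big((z_3-z_1)B^{-5}\big).
\]
It is therefore nonzero and $O((z_3-z_1)^3/B)$. Hence $z_3-z_1\gtrsim B^{1/3}$, and there are $O(B^{2/3})$ solutions $(x_1,y)$.
\end{proof}

For a matrix $M$ with rows $X_1,\dots,X_q$, define
\[
\sigma(M)=\min_{|\gamma|=1}\Big|\sum\gamma_lX_l\Big|,\qquad Z(M)=\mes\Big\{\gamma\in[-W,W]^q:\Big|\sum\gamma_lX_l\Big|\leq1\Big\}.
\]

\begin{prop}\label{matrices}
Let $q^2\leq k/50$, and let $M$ have rows $X(x^{(1)}),\dots,X(x^{(q)})$, where the $x^{(l)}\in\mathcal B$ are random. Then
\begin{itemize}
\item[(i)] $\mathbf E\big[Z(M);\ \sigma(M)\geq B^{-1/4}\big]\lesssim1$;
\item[(ii)] $\mathbf E\big[Z(M);\ \sigma(M)<B^{-1/4},\text{ no two rows proportional}\big]\lesssim W^{-1/5}$.
\end{itemize}
\end{prop}

\begin{proof}
\underline{Step 1: adding one row.}
A subspace $V\subset\R^n$ of dimension $p$ is a graph with bounded slopes over some $p$ coordinates, namely those of a largest minor. Fixing these coordinates shows that
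\begin{equation}\label{onerow}
\mathbf P\big(\dist(X(x),V)\leq z\big)\lesssim z^{n-p}\qquad(z\geq B^{-1}).
\end{equation}
For any ordering of the rows, Lemma~\ref{volume} gives $Z(M)\lesssim\prod_l\min(W,1/d_l)$, and $d_l\geq\sigma(M)$. Given the earlier rows, \eqref{onerow} bounds the expectation of the $l$th factor by $O(1)$ on the event $d_l\geq B^{-1}$. This proves (i). Without that restriction the bound is $O(1+WB^{q-n})=O(B^q)$.

\medskip
\noindent\underline{Step 2: a minimal relation.}
In case (ii), choose a minimal set of rows with $\sigma<B^{-1/4}$. At the cost of a constant factor we may suppose that it is $X_1,\dots,X_{p+1}$, and that $X_{p+1}$ has the largest coefficient in a minimizing unit vector. Then $p\geq1$, and the matrix $M_0$ of the first $p$ rows has $\sigma(M_0)\geq B^{-1/4}$. Moreover $d=d_{p+1}\lesssim B^{-1/4}$, and
\begin{equation}\label{relation}
X_{p+1}=\sum_{l\leq p}c_lX_l+O(d),\qquad1\geq|c_1|\geq\dots\geq|c_p|,
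\end{equation}
after reordering the first $p$ rows.

The first $p$ factors in the bound for $Z(M)$ are at most $B^{1/4}$ each. The factors after the $(p+1)$th can be integrated out by Step 1. Together these cost $O(B^{q^2})$. By \eqref{onerow}, the range $B^{-8}\leq d\lesssim B^{-1/4}$ contributes
\begin{equation}\label{pivot}
\lesssim B^{-(n-p-1)/4}+B^{8-(n-p)}\lesssim B^{-(k-q)/4}
\end{equation}
to the expectation of $\min(W,1/d)$.

\medskip
\noindent\underline{Step 3: very close relations.}
Suppose that $d<B^{-8}$. Since $|X_{p+1}|\sim1$, we have $|c_1|\gtrsim1$. Since $X_{p+1}$ is not proportional to $X_1$, \eqref{separation} and \eqref{angles} give $p\geq2$ and $|c_2|\gtrsim B^{-2}$.

Let $N$ be a $p\times p$ submatrix of $M_0$ whose determinant has the largest absolute value. By Cramer's rule, every column of $M_0$ is a bounded combination of the columns of $N$. Hence $\sigma(N)\gtrsim B^{-1/4}$. Let $\tilde c$ be the vector for which \eqref{relation} holds exactly on these $p$ columns. Then $|\tilde c-c|\lesssim B^{-7}$. So $\tilde c$ satisfies the hypotheses of Lemma~\ref{curve}, and each of the other $n-p$ columns satisfies the inequality of that lemma.

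There are $O(1)$ choices for the positions of the $p$ columns, and $\tilde c$ depends only on their entries. The other columns are independent of these entries. So this case has probability $O(B^{-4(n-p)/3})$. Multiplied by $W$, this is within the bound \eqref{pivot}, because $k\geq13q$.

Altogether the expectation in (ii) is $\lesssim B^{q^2-(k-q)/4}\leq W^{-1/5}$.
\end{proof}

We deduce that polynomial expressions in $r$ have little energy at low frequencies.

\begin{lem}\label{white}
Let $R=B^{2/7}$, $H\geq1$ and $4m^2\leq k/50$. Let $G$ have the form \eqref{shape} with all $r_l=r$, and suppose that $R\leq|\gamma_1+\dots+\gamma_m|\lessapprox W/H$ on $\mathcal K$. Then
\[
\E\|G\|_2^2\lessapprox(BH)^{-1}+W^{-1/5}.
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{moment}. Partition the $2m$ vectors $x^{(l)},y^{(l)}$ into $q$ classes of equal vectors; there are $O(1)$ possible partitions. Let $M$ be the matrix with one row for each class. No two of its rows are proportional. The vector in \eqref{kernel} is $\sum_C\Gamma_CX_C$, where $\Gamma_C$ is the sum of those $\gamma_l$ and $-\gamma_l'$ that belong to the class $C$.

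The admissible $\Gamma$ form a set of measure $\lessapprox Z(M)$, and each fibre of $(\gamma,\gamma')\mapsto\Gamma$ has measure $\lessapprox W^{2m-q}$. The normalized sum $B^{-2mn}\sum_{x,y}$ over the given partition is $\lesssim B^{-n(2m-q)}\mathbf E$. Since $W/B^n=B^{-1}$, Proposition~\ref{matrices}(ii) shows that the matrices with $\sigma(M)<B^{-1/4}$ contribute $\lessapprox W^{-1/5}$.

If $\sigma(M)\geq B^{-1/4}$, then $|\Gamma|\lessapprox B^{1/4}$, which is much smaller than $R$. So $\sum\gamma_l$ is not a sum of some of the $\Gamma_C$. This means that some class contains both an $x^{(l)}$ and a $y^{(l')}$. Hence $q\leq2m-1$, and $\sum\gamma_l$ is linearly independent of the $\Gamma_C$. The bound on $\sum\gamma_l$ then reduces the measure of each fibre to $\lessapprox W^{2m-q}/H$. By Proposition~\ref{matrices}(i), these matrices contribute $\lessapprox(BH)^{-1}$.
\end{proof}

\subsection{The exceptional set in short intervals}

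Choose the integer $I$ so that the numbers
\[
h_i=5^{i-I}k/8\qquad(0\leq i\leq I)
\]
have $\frac15<h_0\leq1$, and put $\ell_i=B^{h_i}/W$. Since $5^{I-1}<k/8$ and $k\geq10^{16}$,
\begin{equation}\label{fewrows}
4^{I+1}<16(k/8)^{\log4/\log5}\leq k/50.
\end{equation}
A \emph{cell} is an interval $[j\delta,(j+1)\delta)$ with $j\in\Z$.

\begin{prop}\label{cover}
With high probability, $\mathcal E_{k+1}$ is covered by unions of cells $\mathcal S_1,\dots,\mathcal S_{I+1}$ with the following properties.
\begin{itemize}
\item[(i)] For $i\leq I$, every interval of length $\ell_i$ meets $\lessapprox B^{32h_i/35}$ cells of $\mathcal S_i$.
\item[(ii)] We have $\mes\mathcal S_{I+1}\lessapprox W^{-5/56}$.
\end{itemize}
\end{prop}

\begin{proof}
Fix an even Schwartz function $\varphi\geq\mathbf 1_{[-1,1]}$ with $\widehat\varphi$ compactly supported. Let $A_i$ be convolution with $\ell_i^{-1}\varphi(\cdot/\ell_i)$. With $R=B^{2/7}$, define the real functions
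\[
g_0=(P_{WB^{2\epsilon}}-P_R)r,\qquad g_i=(1-P_R)A_i(g_{i-1}^2)\quad(1\leq i\leq I).
\]
This alternation of squaring and filtering resembles Mallat's scattering transform~\cite{Mallat}.

By induction, $g_i$ has the form \eqref{shape} with $m=2^i$. By \eqref{fewrows}, Lemma~\ref{white} applies to it, with $H=B^{h_i}$ if $i\geq1$ and $H=1$ if $i=0$. So with high probability
\begin{equation}\label{energies}
\|g_i\|_2^2\lessapprox B^{-\max(1,h_i)}\qquad(0\leq i\leq I).
\end{equation}
Assume this. Then for $i\geq1$,
\begin{equation}\label{lowpart}
\|P_RA_i(g_{i-1}^2)\|_\infty\lesssim R\|g_{i-1}\|_2^2\lessapprox B^{-5h_{i-1}/7}=B^{-h_i/7}.
\end{equation}
Define
\[
S_i=\big\{|g_{i-1}|\geq B^{-h_{i-1}/7},\ |g_i|<B^{-h_i/7}\big\}\quad(1\leq i\leq I),
\]
and $S_{I+1}=\{|g_I|\geq B^{-h_I/7}\}$. By \eqref{energies}, $\mes S_{I+1}\lessapprox B^{-5h_I/7}=W^{-5/56}$. If $t\in S_i$ with $i\leq I$, then \eqref{lowpart} gives $A_i(g_{i-1}^2)(t)\lessapprox B^{-h_i/7}$. Therefore
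\[
\mes\big(S_i\cap[t-\ell_i,t+\ell_i]\big)\leq B^{2h_{i-1}/7}\ell_iA_i(g_{i-1}^2)(t)\lessapprox\ell_iB^{-3h_i/35}.
\]

Let $\mathcal S_i$ be the union of the cells in which $S_i$ has relative measure at least $1/(I+1)$. These estimates give (i) and (ii). If a cell meets $\mathcal E_{k+1}$, then $r$ vanishes on it. By \eqref{maindiagonal}, $|g_0|\geq B^{-h_0/7}$ throughout the cell. So the cell is covered by $S_1,\dots,S_{I+1}$, and it belongs to some $\mathcal S_i$.
\end{proof}

\subsection{One more variable and the end of the argument}

Fix $\beta_1,\dots,\beta_{k+1}$ for which Proposition~\ref{cover} holds, and write $\lambda=\beta_{k+2}$. By Markov's inequality, \eqref{goal} follows if the pairs $(t,\lambda)$ with $t\in\mathcal E_{k+2}$ form a set of measure $\lessapprox W^{-3/40}$.

For each $0\leq z\leq k$, choose a value $T(z)\sim B^{z-k}$ of $x^k/W$ allowed in \eqref{descent}. Given a pair $(t,\lambda)$ as above, start with $z_0=k$. As long as $z_j\geq k/8$, use \eqref{descent} to choose $i_j$ with
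\begin{equation}\label{chain}
t-\lambda T(z_j)\in\mathcal S_{i_j}.
\end{equation}
If $i_j=I+1$, stop. Otherwise put $z_{j+1}=z_j-h_{i_j}$, which is non-negative. Since $h_i>1$ for $i\geq1$, there are at most $k$ steps. So there are $O(1)$ possible sequences $(i_j)$, and we may treat each separately.

If the sequence ends with $I+1$, then the last condition \eqref{chain} alone confines $(t,\lambda)$ to a set of measure at most $\mes\mathcal S_{I+1}\lessapprox W^{-5/56}$. This is enough, since $\frac5{56}>\frac3{40}$.

Otherwise the sequence ends with some $z_N<k/8$. Fix $t$. The map $\lambda\mapsto t-\lambda T(z_j)$ sends an interval of length $B^{-z_{j+1}}$ to an interval of length $\sim\ell_{i_j}$. The preimage of a cell has length $\lesssim B^{-z_j}$. By Proposition~\ref{cover}(i), the solutions of \eqref{chain} in an interval of length $B^{-z_{j+1}}$ can be covered by
\[
\lessapprox B^{32(z_j-z_{j+1})/35}
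\]
intervals of length $B^{-z_j}$. Cover $[1,2]$ by $O(B^{z_N})$ intervals of length $B^{-z_N}$, and apply this for $j=N-1,\dots,0$ in turn. The $\lambda$ that satisfy all the conditions \eqref{chain} have measure
\[
\lessapprox B^{z_N}B^{32(k-z_N)/35}B^{-k}=B^{-3(k-z_N)/35}\leq W^{-3/40}.
\]
Integrating in $t$ proves \eqref{goal}, and hence \eqref{sixbound}.

Finally, $\lfloor\log_2k\rfloor\leq53$ for $k<10^{16}$. Together with \eqref{necessary} and \eqref{logbound}, this gives the last assertion of the theorem. \qed

\appendix

\section{From high probability to generic coefficients}

\begin{lem}\label{BC}
Let $J\subset(0,\infty)$ be a compact interval of positive length. Suppose that, for all large $B$ and with high probability in $U$, every $t\in J$ satisfies $|t-F(x)/W|\leq3\delta$ for some $x\in\N^s$. Then $F$ fills the half-line for almost every $\beta\in U$.
\end{lem}

\begin{proof}
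Let $W$ run through a geometric progression whose ratio is so close to $1$ that the intervals $WJ$ cover a half-line. The measures $O(B^{-\epsilon})$ of the exceptional sets are summable. By the Borel--Cantelli lemma, almost every $\beta$ lies in only finitely many of them. For such $\beta$, every large $\mu$ has $|F(x)-\mu|\lesssim\mu^{-\epsilon/k}$ for some $x\in\N^s$. This gives \eqref{waring} with $\eta=\epsilon/(2k)$.
\end{proof}

In the proofs of Theorems~\ref{thmforms} and~\ref{thmadditive}, the cube $U$ is a neighbourhood of an arbitrary member of the family. Countably many such cubes cover the family, so the conclusion holds generically.

\end{document}
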